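\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title[Tangle Solutions for Four-Plat Products]{Classification of Tangle Solutions for Four-Plat Products, and the Berge Conjecture for Strongly Invertible Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{THM}{Theorem}
\newtheorem{COR}[THM]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\widetilde}
\newcommand{\nibf}{\noindent\textbf}
\newcommand{\asc}{\operatorname{asc}}

\begin{document}
\maketitle

\section*{Abstract}

A recombinase acting on unknotted circular DNA gives rise to a pair of tangle equations, one for the unknotted substrate and one for the product. We classify the solutions for every four-plat product. The two tangles exchanged by the protein are taken to be rational, and nothing is assumed about the outside tangle. We show that the double branch cover of the outside tangle is a solid torus or the exterior of a Berge knot.

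The key step is a proof of the Berge conjecture for strongly invertible knots. It follows that a counterexample to the full conjecture would have to be a hyperbolic knot with no symmetries.

\section{Introduction}

A site-specific recombinase binds a DNA molecule at two short sequences, cuts it there, and rejoins the ends in a new way. If the molecule is a circle, its knot or link type may change, and the product can be identified in the laboratory. The tangle model of Ernst and Sumners~\cite{ES} turns this observation into equations. The protein replaces a tangle $P$ by a tangle $R$ and leaves an outside tangle $O$ alone. In the most common experiment the substrate is unknotted and the product is a four-plat, so that
\begin{equation}\label{eqs}
N(O+P)=\text{unknot},\qquad N(O+R)=b(p,q).
\end{equation}
To solve these equations is to list the shapes of the DNA that are consistent with the experiment.

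\subsection{From torus products to all four-plats}

Buck and Verjovsky Marcotte~\cite{BV} solved the equations for the integrase family, with products the $(2,n)$ torus knots and links for $n\le 7$. They used work of Kronheimer, Mrowka, Ozsv\'ath and Szab\'o~\cite{KMOS} to exclude outside tangles with hyperbolic double branch cover, and they singled out this hyperbolic case as the first thing to understand for larger products. Hirasawa and Shimokawa~\cite{HS} had earlier treated $(2,2k)$ torus link products.

For general four-plats, hyperbolic solutions do occur. The double branch cover of $O$ is the exterior of a strongly invertible knot in $S^3$ with a lens space surgery. Berge~\cite{Berge} constructed a large family of knots with lens space surgeries, and the \emph{Berge conjecture} asserts that there are no others. Greene~\cite{Gr13} determined which lens spaces arise by integral surgery, and hence which four-plats can be products of a single band move (see also~\cite{Bao}). The knots themselves, and so the tangles $O$, have remained undetermined. The conjecture is known for non-hyperbolic knots~\cite{Mos,BL,Wang,Wu}, for knots of genus $g$ with surgery slope at least $4g-1$~\cite{Bak}, for knots of tunnel number one (Li, Moriah and Pinsky~\cite{LMP}), and for knots of genus at most five (Schmalian and Sivek~\cite{SS}).

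Watson~\cite{Wat} pointed out that the conjecture splits into two steps. One must show that a knot with a lens space surgery is strongly invertible, and that a strongly invertible knot with such a surgery is a Berge knot. The second step is the one the tangle model needs, and we carry it out.

\begin{THM}\label{berge}
Let $K\subset S^3$ be a nontrivial strongly invertible knot, and suppose that an integral surgery on $K$ yields a lens space. Then $K$ is a Berge knot, and the surgery arises from Berge's construction.
\end{THM}

Knots of tunnel number one are strongly invertible, so this contains the result of~\cite{LMP} for $S^3$. Our proof does not use that result. Theorem~\ref{berge} gives the classification of solutions.

\begin{THM}\label{tangles}
Let $P\neq R$ be rational tangles, and let $O$ be any tangle satisfying~\eqref{eqs}. Then the solution belongs to one of three classes.
\begin{enumerate}
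\item[1.] $O$ is rational.
\item[2.] $O$ is a generalized Montesinos tangle, the quotient of a nontrivial torus knot exterior by a strong inversion.
\item[3.] $O$ is the quotient, by a strong inversion, of the exterior of a Berge knot that is not a torus knot. The tangles $P$ and $R$ have distance one, and they correspond to the meridian and to a surgery slope of Berge's construction.
\end{enumerate}
Conversely, every Berge knot, with each of its lens space surgeries, gives a solution.
\end{THM}

We do not prove the full Berge conjecture, but only one kind of knot is left.

\begin{COR}\label{asym}
A counterexample to the Berge conjecture must be a hyperbolic knot whose complement has no nontrivial isometry.
\end{COR}

Section~2 recalls tangles, double branch covers and the results on lens space surgeries that we quote. Section~3 sets up the model and explains the strategy. Section~4 studies how a Seifert surface meets one bridge sphere of the product. Section~5 moves the bridge sphere. Section~6 proves the three results above, and Section~7 lists some questions.

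\section{Tangles, Four-Plats and their Double Branch Covers}

A \emph{tangle} is a ball containing two properly embedded arcs. We write $A+A'$ for the sum of two tangles, $N(A)$ for the numerator closure, and $\wt A$ for the double cover of the ball branched over the arcs. A tangle is rational if and only if $\wt A$ is a solid torus~\cite{Lic}. The four-plat, or two-bridge link, $b(p,q)$ has double branch cover $L(p,q)$. Conversely, a link whose double branch cover is a lens space is a four-plat~\cite{HR}. Replacing one rational tangle by another changes the double branch cover by a Dehn surgery. The \emph{distance} between the tangles is the distance between the two slopes.

\subsection{Lens space surgeries}

Let $K\subset S^3$ be a nontrivial knot of genus $g$, and suppose that surgery on $K$ with integral slope $p>0$ yields a lens space $Y$. The \emph{dual knot} $K'\subset Y$ is the core of the surgery torus. It is \emph{one-bridge} if it can be isotoped to meet each solid torus of a genus one Heegaard splitting in one unknotted arc. Throughout the paper we put
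\[ m=p-2g. \]
We use the following results.

\begin{enumerate}
\item[(F1)] If $K'$ is one-bridge, then $K$ is doubly primitive with surface slope $p$, that is, the surgery arises from Berge's construction (\cite[Theorem 2]{Berge}; see also~\cite{Hed}). Every doubly primitive knot is on Berge's list~\cite[Theorem 1.3]{Gr13}.
\item[(F2)] If $K$ is not hyperbolic, it is a torus knot or a cable of a torus knot, and the surgery arises from Berge's construction~\cite{Mos,BL,Wang,Wu}. Among nontrivial knots, only torus knots have non-integral lens space surgeries~\cite{CGLS}.
\item[(F3)] If $p\ge 4g-1$, then $K'$ is one-bridge~\cite{Bak}.
\item[(F4)] If $\iota$ is a strong inversion of $K$, then the exterior of $K$ contains a Seifert surface $F$ of genus $g$ with $F\cap\iota F=\emptyset$~\cite[Theorem 1.3]{HHS}.
\item[(F5)] Write $p/q=[a_1,\dots,a_r]^-$ with all $a_i\ge2$. Let $\Lambda(p,q)$ be the lattice whose Gram matrix has diagonal entries $a_i$, entries $-1$ next to the diagonal, and zeros elsewhere. If $Y\cong\pm L(p,q)$, then one of $\Lambda(p,q)$ and $\Lambda(p,p-q)$ is the orthogonal complement of a \emph{changemaker} $\sigma$. This is an integer vector with $1=\sigma_0\le\sigma_1\le\cdots$ and $\sigma_i\le 1+\sum_{l<i}\sigma_l$. Moreover $\sum\sigma_i^2=p$ and $\sum\sigma_i=m$. See \cite[Theorem 1.6]{Gr13} and \cite[Section 3]{Gr15}.
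\end{enumerate}

\begin{lem}\label{arith}
If $m\le5$, then $p\ge 4g-1$. If $m\ge6$ and $Y\cong\pm L(p,q)$ with $q\ge2$, then $q>p/m$.
\end{lem}

\nibf{Proof.} The changemakers with sum at most $5$ are those with all entries $1$, together with $(1,2)$, $(1,1,2)$, $(1,1,1,2)$, $(1,2,2)$ and $(1,1,3)$. Each has $p\le 2m+1$, which is the first claim.

Suppose that $m\ge6$ and $2\le q\le p/m$. Since $p$ and $q$ are coprime, $p/q>m$. Let $r$ be the rank of $\sigma^\perp$, so that $r+1\le m$. The continued fraction of $p/(p-q)$ has the positive remainders $p-q,p-2q,\dots,p-mq$, so it has at least $m$ terms. Hence $\sigma^\perp\cong\Lambda(p,q)$.

The first diagonal entry of the inverse Gram matrix of $\Lambda(p,q)$ is $q/p$. By the Cauchy--Schwarz inequality, any lattice vector with nonzero first coordinate has norm at least $p/q>m$. So vectors of norm at most $m$ do not span $\sigma^\perp\otimes\mathbb Q$.

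On the other hand, let $\epsilon_0,\dots,\epsilon_r$ be the orthonormal basis and let $1\le i\le r$. If $\sigma_i\le\sum_{l<i}\sigma_l$, then $\sigma_i$ is a sum of distinct earlier entries. This gives a vector $-\epsilon_i+\sum_{l\in I}\epsilon_l\in\sigma^\perp$, with $I\subset\{0,\dots,i-1\}$, of norm at most $i+1\le m$. Otherwise $-\epsilon_i+2\epsilon_0+\epsilon_1+\dots+\epsilon_{i-1}$ lies in $\sigma^\perp$. Its norm is $i+4$, and in this case $m\ge\max(6,2i+1)\ge i+4$. These $r$ vectors are independent, a contradiction. \hfill$\Box$

\section{The Model}

In Sections 3--5 we assume that $K$ is hyperbolic, that $\iota$ is a strong inversion of $K$, and that $m\ge6$. Our goal is to show that $K'$ is one-bridge.

\subsection{The product and the arc}

The involution $\iota$ of the knot exterior $M$ extends over $Y$. The quotient is $S^3$, and the branch set is a four-plat $B$, the product. The dual knot $K'$ projects to an arc $\beta$ with both ends on $B$. The surgery torus projects to a ball neighbourhood $U$ of $\beta$, which is the ball of the tangle $R$. The graph $G=B\cup\beta$ is connected, so its exterior is irreducible.

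Take $F$ as in (F4). It projects homeomorphically to a surface $Q$ in the exterior of $U$, disjoint from $B$. We identify $Q$ with $F$. Since $F$ is incompressible in $M$, the surface $Q$ is incompressible in the exterior of $G$.

A \emph{level} is a bridge sphere $S$ for $B$ that meets $U$ in $j=j(S)\geq 1$ disks, each missing $B$ and meeting $\beta$ once. We call these disks \emph{vertices} and usually treat them as points. The four points of $S\cap B$ are the \emph{punctures}. The level bounds a lower ball $X^-$ and an upper ball $X^+$. They lift to solid tori $V^-$ and $V^+$ with common boundary a Heegaard torus $T$. The involution acts as $-1$ on $H_1(T)$ and on $H_1(V^\pm)$. Let $\mu^\pm\in H_1(T)$ be the meridians, and fix isomorphisms
\[\psi\colon H_1(V^-)\to\Z,\qquad \phi\colon H_1(V^+)\to\Z .\]
We also apply $\psi$ and $\phi$ to classes on $T$. Thus $|\psi(\mu^+)|=p$.

Choose an end of $\beta$, and number the vertices $w_1,\dots,w_j$ starting from it. Label the points of $K'\cap T$ in order by $\Z/2j$, so that $i$ and $1-i$ lie over $w_i$. Let $c_i$ be the arc of $K'$ from $i-1$ to $i$. Then $\iota c_i=c_{2-i}$. The two invariant arcs $c_1$ and $c_{j+1}$ are the \emph{end arcs}.

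We keep $Q$ transverse to $S$, with $\partial F$ crossing the meridian at each label exactly $p$ times. The arcs of $F\cap T$ are \emph{edges}. An edge joins labels of opposite parity, because $F$ and $T$ are orientable and $T$ separates. The edges cut $\partial F$ into \emph{corners}, and $p$ corners run along each $c_i$. The components of $F$ cut along $T$ are \emph{pieces}; each is \emph{lower} or \emph{upper}. A \emph{monogon} is a disk piece with one corner. A \emph{cycle} of order $n\ge2$ is a disk piece with $n$ corners, all on the same arc $c_i$. (Its boundary is a Scharlemann cycle.) We say that $Q$ is \emph{clean} at $S$ if every arc and circle of $Q\cap S$ is essential in $Q$.

\subsection{Strategy}

We look for a level with $j=1$ and an unknotted arc on each side. Intersecting a Seifert surface with a Heegaard torus is the method of Goda and Teragaito~\cite{GT} and Baker~\cite{Bak}. The symmetry adds one fact: the edges of $F$ are disjoint from those of $\iota F$, so together they project to an embedded graph on a four-punctured sphere.

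At a clean level with $j\ge2$, an Euler characteristic count produces at least $m+1$ disjoint configurations called clusters, all with their cycles on the same side. Say this is the lower side. We then move the level upwards, and show that the cycles survive. The only move that threatens them all at once is pushing across a monogon next to the cycles. If such a monogon existed, each cluster would have so many corners that the clusters could not all fit in $F$. So lower cycles persist to the top of a thin position, which is absurd.

The count of ascents in Section~4.2 is adapted from the Duncan--Howie bound on stable commutator length~\cite{DH}, in the form given by Chen~\cite{Chen}. Clusters come from the work of Lee, Oh and Teragaito~\cite{LOT} on reducing spheres. Section~5 uses a variant of Gabai's thin position~\cite{Gab} which allows once-punctured disks, as do Taylor and Tomova~\cite{TT}. We prove everything we need about these notions.

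\section{Cycles and Clusters}

In this section the level $S$ is fixed.

\subsection{Cycles lie on end arcs}

Let $f$ be a cycle on an arc $c\subset V^-$. For an edge $e$ joining the ends of $c$, let $\psi(e)$ be the class of the loop $c\cup e$, oriented by $c$. We state the next lemma for $V^-$; it holds equally for $V^+$ and $\phi$.

\begin{lem}\label{cycle}
\textup{(a)} If $f$ has order $n$, then the numbers $\psi(e)$, for $e$ an edge of $f$, have sum zero and greatest common divisor one, and $1\le|\psi(e)|\le n-1$.

\textup{(b)} No other arc of $K'\cap V^-$ carries a cycle of $F$ or of $\iota F$.
\end{lem}

\nibf{Proof.} Write $V=V^-$. Consider $k=1$ or $2$ disjoint cycles $f_i$, of orders $n_i$, on distinct arcs. Let $Z$ be a regular neighbourhood in $V$ of the union of $T$, these arcs and these cycles, and let $V'$ be the closure of $V\setminus Z$. The surface $\partial V'$ comes from $T$ by adding $k$ tubes and compressing along $k$ homologically independent curves. So it is a torus. By excision and duality,
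\[H_1(V,V')\cong H^2(Z,T)\cong\textstyle\bigoplus_i\Z/n_i .\]
Hence $H_1(V')$ maps onto the subgroup of index $d=\prod n_i$ in $H_1(V)$. In particular $V'$ does not lie in a ball. The torus $\partial V'$ compresses in $V$, so it compresses in $V'$, and $V'$ is a solid torus of winding number $d$.

Pass to the infinite cyclic cover of $V$, indicated by a hat, and let $A=\Z[t^{\pm1}]$. A lift of $f_i$ has its corners on lifts of its arc, indexed by integers. Let $P_i(t)$ be the sum of $t^{\text{index}}$ over these $n_i$ corners. Then $H_2(\hat Z,\hat T)=0$ and $H_1(\hat Z,\hat T)=\bigoplus A/(P_i)$. The sequence of the triple $(\hat V,\hat Z,\hat T)$ becomes
\[0\to A/(t-1)\to A/(t^d-1)\to\textstyle\bigoplus_i A/(P_i)\to0 .\]
Comparing orders of modules gives $\prod P_i=1+t+\dots+t^{d-1}$ up to a unit.

For $k=1$, the indices of the corners are therefore $n$ consecutive integers, each occurring once. The numbers $\psi(e)$ are the successive differences of the indices around $\partial f$. This proves (a). For $k=2$, comparing degrees gives $(n_1-1)+(n_2-1)=n_1n_2-1$. This is impossible for $n_1,n_2\ge2$, which proves (b). \hfill$\Box$

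\smallskip

If $f$ is a cycle on $c_i$, then $\iota f$ is a cycle of $\iota F$ on $c_{2-i}$, in the same solid torus. So by (b), \emph{cycles occur only on end arcs}.

An edge joining $i$ to $1-i$ projects to an embedded \emph{loop} at $w_i$. The loop does not lift to a closed curve, so it has one puncture on one side and three on the other. We say that it \emph{surrounds} the single puncture. The once-punctured disk it bounds lifts to a disk in $T$. Two loops at $w_i$ that surround the same puncture are nested, and the two edges are homotopic rel endpoints in $T$. If they surround different punctures, the two edges form an essential curve on $T$. Indeed, in the universal cover of $T$, the ends of such an edge are exchanged by the half-turn about a lift of the surrounded puncture.

Given a set of loops at one vertex, its \emph{petals} are the outermost disks, one for each puncture surrounded. By Lemma~\ref{cycle}(a), the values $\psi(e)$ on a cycle are not all equal. So \emph{every cycle has at least two petals}.

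\subsection{A clean level has many clusters}

Let $j\ge2$. It is convenient to name the labels $-1,0,1,2$ as $u',u,v,v'$. Thus $c_0$ runs from $u'$ to $u$, the end arc $c_1$ from $u$ to $v$, and $c_2$ from $v$ to $v'$.

A \emph{wing} is a disk piece that has all its corners on $c_0\cup c_2$ and has an edge joining $u$ to $v$. Following its boundary, each edge runs from the end of one corner to the start of the next. So its edges are of the types
\[u\to v,\qquad v'\to u',\qquad v'\to v,\qquad u\to u' .\]
The first two types occur equally often, and project to loops at $w_1$ and at $w_2$ respectively. The last two project to arcs joining $w_1$ and $w_2$; we call them \emph{links}.

A \emph{cluster} on $c_1$ is a disk in $F$ made of cycles on $c_1$ and wings, glued along all of their $uv$ edges. These are its \emph{inner edges}. The cycles and wings are the nodes of a tree, whose leaves are wings. Clusters on the other end arc are defined by numbering from the other end.

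Suppose that a cluster has $k$ cycles and $E$ inner edges. Then it has $E-k+1$ wings. Each cycle has at least two petals, so at most $E-k$ inner edges surround any one puncture. Hence
\begin{equation}\label{wings}
\#\{\text{wings}\}>\#\{\text{inner edges surrounding a given puncture}\}.
\end{equation}

\begin{prop}\label{clean}
Suppose that $j\ge2$ and $Q$ is clean at $S$. Then all cycles lie on a single end arc, and there are at least $m+1$ clusters on that arc.
\end{prop}

\nibf{Proof.} Order the arcs by $c_3<c_4<\dots<c_{2j}=c_0<c_1<c_2$. Orient the boundary of each piece as $\partial F$ is oriented. An edge joining labels $i$ and $l$ gives a passage from a corner on $c_i$ to a corner on $c_{l+1}$ on one of its sides. On its other side it gives a passage from $c_l$ to $c_{i+1}$. Call a passage an \emph{ascent} if it is strictly increasing. Since $i\ne l$, exactly one of the two passages is an ascent, unless the edge ends at the label $2$. In that case neither is.

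There are $pj$ edges, of which $p$ end at the label $2$. The Euler characteristics of the pieces add up to $\chi(F)+pj$. Writing $\asc(f)$ for the number of ascents of a piece $f$, we get
\begin{equation}\label{count}
\sum_f\bigl(\chi(f)-\asc(f)\bigr)=\chi(F)+p=m+1 .
\end{equation}
A positive term comes from a disk without ascents. As $Q$ is clean, such a disk is a cycle. So cycles exist, and we number from an end for which $c_1$ carries one. If $c_{j+1}$ also carries a cycle, then by Lemma~\ref{cycle}(b) it lies on the other side of $T$, and so $j\ge3$.

Glue the pieces back together along all edges joining $0$ to $1$. If $c_{j+1}$ carries a cycle, glue also along all edges joining $j$ to $j+1$. Each glued edge accounts for one ascent, which is $c_0\to c_2$ or $c_j\to c_{j+2}$. So the contribution of a glued component to~\eqref{count} is its Euler characteristic minus the number of its other ascents. Hence at least $m+1$ components are disks with no other ascents.

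Consider a piece in such a disk. If it has no ascent, it is a cycle. If it has ascents, they are all $c_0\to c_2$ or all $c_j\to c_{j+2}$, since these two pairs of arcs lie on opposite sides of $T$. Its least corner begins an ascent and its greatest corner ends one, so it is a wing for one of the two ends. It follows that each of these disks is a cluster.

It remains to rule out cycles on both end arcs. Suppose there are such cycles. By symmetry we may assume that there is a cluster on $c_1\subset V^-$ and a cycle $f'$ on $c_{j+1}\subset V^+$. The inner edges give at least two petals at $w_1$, and $f'$ gives at least two at $w_j$. A vertex with two petals cannot lie in a petal of the other vertex. So there are exactly two petals at each vertex, and their complement is an annulus without punctures.

Let $e_1$ and $e_2$ be inner edges surrounding the two punctures at $w_1$, and let $s=e_2-e_1\in H_1(T)$. This essential curve is disjoint from the edges of $f'$. By Lemma~\ref{cycle}(a), two of those edges form a curve on which $\phi\neq0$. The two curves are parallel, so $\phi(s)\ne0$.

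Every wing has a loop at $w_2$, and $w_2\ne w_1,w_j$. A loop cannot lie in the annulus, so $w_2$ lies in a petal. We claim that there is a constant $\gamma$ such that each wing $W$ of the cluster satisfies
\begin{equation}\label{two}
x\gamma+\rho\,\phi(s)=0,
\end{equation}
where $x$ is the number of corners of $W$ and $\rho$ is the number of its inner edges homotopic to $e_2$.

Suppose first that the petal is at $w_1$; say it is the petal of $e_1$. Choose an arc $h$ from $v$ to $v'$ in the lifted petal, and put $\gamma=\phi(c_2-h)$. By symmetry $\phi(c_0+\iota h)=\gamma$. All edges of $W$ other than those counted by $\rho$ lie in the lifted petal, so~\eqref{two} is the equation $\phi(\partial W)=0$. Suppose next that the petal is at $w_j$. Then $W$ has no links, and all its $v'u'$ edges are homotopic to a single edge $e'$. Now~\eqref{two} holds with $2\gamma=\phi(e_1+c_2+e'+c_0)$.

By~\eqref{wings} some wing has $\rho=0$, so $\gamma=0$. Some wing has $\rho>0$, so $\phi(s)=0$. This is a contradiction. \hfill$\Box$

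\smallskip

A clean position with $j\ge 2$ therefore has a \emph{type}, which is \emph{lower} or \emph{upper} according to the side containing its cycles.

\subsection{A monogon next to the clusters forces them to be large}

Here $Q$ need not be clean.

\begin{prop}\label{kink}
Suppose that $j\ge2$ and that there is a monogon on $c_0$ or on $c_2$. Then there are fewer than $m$ clusters on $c_1$.
\end{prop}

\nibf{Proof.} We may assume $c_1\subset V^-$. The arcs $c_0$ and $c_2$ carry $2p$ corners in total. So it suffices to show that the wings of any one cluster have more than $2p/m$ corners. Fix a cluster. Let $E$ be its number of inner edges and $n$ the largest order of its cycles. Its wings have at least $2E\ge2n$ corners. By Lemma~\ref{cycle}(a), any two inner edges satisfy
\begin{equation}\label{diff}
|\psi(e-e')|\le 2(n-1).
\end{equation}

The edge of the monogon projects to an arc from $w_1$ to $w_2$ that crosses no other edge. Let $h$ be its lift from $v$ to $v'$. The monogon and its image under $\iota$ show that $c_2$ is homotopic in $V^+$ to $h$, and $c_0$ to the reverse of $\iota h$. Making these replacements in the boundary of a wing $W$ gives a closed curve on $T$. Its class $[W]\in H_1(T)$ vanishes in $V^+$. Thus
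\begin{equation}\label{mer}
[W]\in\Z\mu^+,\qquad\text{and so}\qquad \psi([W])\in p\Z .
\end{equation}

Let $\Omega\subset S$ be the complement of the petals of the inner edges. There is a loop at $w_2$. So if $w_2\in\Omega$, then $\Omega$ contains a puncture, and there are two or three petals. This leaves three cases.

\smallskip
\nibf{Case 1: $w_2$ lies in a petal.} Let $e_0$ be an inner edge of this petal. The arcs $h$ and $\iota h$, the links and the $v'u'$ edges all lie in the lifted petal. Hence $[W]=\sum(e-e_0)$, summed over the inner edges $e$ of $W$.

Suppose that some leaf has its inner edge in another petal. Its class is then nonzero, so~\eqref{diff} and~\eqref{mer} give $p\le2(n-1)$. The wings have more than $p$ corners.

Otherwise choose a cycle, of order $n'$ say, all but at most one of whose neighbours are leaves. It has $n'-1$ edges homotopic to $e_0$, so its last edge has $\psi=-(n'-1)\psi(e_0)$. Lemma~\ref{cycle}(a) gives $\psi(e_0)=\pm1$. Now sum over all wings. Since $\psi(e)$ sums to zero on each cycle, $\sum_W\psi([W])=\mp E$. By~\eqref{mer}, $E\ge p$, and the wings have at least $2p$ corners.

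\smallskip
\nibf{Case 2: $w_2\in\Omega$, and there are three petals.} Then $\Omega$ is a once-punctured triangle, and it lifts to a hexagon in $T$. Lift the hexagon to the plane, with its centre at the origin. Its corners are lifts $z_0,z_1,z_2$ of $v$ and lifts $-z_0,-z_1,-z_2$ of $u$. It contains a lift $z'$ of $v'$ and the lift $-z'$ of $u'$. Choose the notation so that $h$ starts at $z_0$.

We compute $[W]$ by adding displacement vectors. Each corner contributes $z'-z_0$. An inner edge contributes $z_i+z_l$ with $i\ne l$. A $v'u'$ edge contributes $-2z'$, and a link contributes $z_i-z'$ for some $i$. The terms in $z'$ cancel. With $A_i=z_i-z_0$, we find
\[[W]=x_1A_1+x_2A_2,\qquad x_i\ge0,\qquad 1\le x_1+x_2\le\#\{\text{corners of }W\}.\]
The classes $A_1$ and $A_2$ form a basis of $H_1(T)$, and each is a difference of two inner edges. So $[W]\ne0$, and~\eqref{diff} and~\eqref{mer} show that $W$ has at least $p/(2(n-1))$ corners. A cycle of order $n$ is adjacent to $n$ different wings. So the wings have more than $p/2$ corners, and $p/2>2p/m$.

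\smallskip
\nibf{Case 3: $w_2\in\Omega$, and there are two petals.} Let $e_1$ and $e_2$ be inner edges in the two petals, and put $s=e_1-e_2$. We first show that $s\cdot\mu^+=\pm1$.

The region $\Omega$ has two corners at $w_1$. It lifts to an annulus with core $s$, whose boundary circles are exchanged by $\iota$. Call a link \emph{crossing} if it reaches $w_1$ at the corner of $\Omega$ not used by $h$. The arcs $h$ and $\iota h$ start on opposite sides of the annulus. So the curve representing $[W]$ runs across the annulus once for each $v'u'$ edge and once for each crossing link, always in the same direction. With a suitable sign convention,
\begin{equation}\label{cross}
s\cdot[W]=\#\{\text{inner edges of }W\}+\#\{\text{crossing links of }W\}>0 .
\end{equation}
Orient $\mu^+$ so that every $[W]$ is a positive multiple of it. If the cluster has no crossing link, then a leaf has $s\cdot[W]=1$, and so $s\cdot\mu^+=1$.

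Suppose there is a crossing link, and let $h'$ be its lift from $v'$ to $v$. Put $s'=h+h'$, so that $s\cdot s'=1$. The projection of $h\cup h'$ separates the two petals. It lifts to a closed curve, so it has two punctures on each side. It therefore cuts $\Omega$ into two once-punctured triangles $\Omega_1$ and $\Omega_2$, where $\Omega_i$ borders the petal of $e_i$.

Any link forms a closed curve in $T$ with $h$ or $\iota h$, and with $h'$ or $\iota h'$. So it cannot cut off the puncture of its triangle, and its projection is parallel to that of $h$ or $h'$. A link and the adjacent corner thus contribute $s'$ to $[W]$ if the link is crossing, and $0$ if not.

A $v'u'$ edge $e'$ projects into some $\Omega_l$. It is a diagonal of the hexagon lying over $\Omega_l$, and this shows that $e_l+h+e'+\iota h'=0$. Hence $e_i+h+e'-\iota h=s'+(e_i-e_l)$.

Let $E_1$ and $E_2$ be the numbers of inner edges in the two petals, and let $E_1'$ be the number of $v'u'$ edges in $\Omega_1$. Summing over the wings, we get
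\[\sum_W[W]=y\,s'+(E_1-E_1')\,s\]
for some integer $y$. Since $0\le E_1'\le E_1+E_2$, we have $|E_1-E_1'|\le\max(E_1,E_2)$. By~\eqref{wings} this is less than the number of wings. But each $[W]$ is a positive multiple of $\mu^+$. So the coefficient of $s$ in $\mu^+$ is zero. Thus $\mu^+=s'$, and again $s\cdot\mu^+=1$.

It follows that $Y\cong\pm L(p,q)$, where $q=|s\cdot\mu^-|=|\psi(s)|$. Take a cycle of the cluster, with $n_i$ edges homotopic to $e_i$. By Lemma~\ref{cycle}(a), $\psi(e_1)$ and $\psi(e_2)$ are nonzero and coprime, and $n_1\psi(e_1)+n_2\psi(e_2)=0$. Hence
\[2\le q=|\psi(e_1)|+|\psi(e_2)|\le n_2+n_1\le n .\]
Lemma~\ref{arith} gives $q>p/m$. So the wings have at least $2n>2p/m$ corners. \hfill$\Box$

\section{Moving the Level}

\subsection{Thin presentations}

Sweep out $S^3$ by bridge spheres for $B$, and place $\beta$ at heights between the minima and the maxima of $B$. We allow isotopies of $S^3$ that preserve $B$ as a set, and they carry $\beta$, $U$ and $Q$ along.

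A \emph{box} is a cylinder that meets each sphere in an interval of heights in a disk containing at most one puncture. It is a \emph{cup} if $\beta$ meets its boundary, and does so only in the top disk. It is a \emph{cap} if the same holds with the bottom disk. Inside a box, $\beta$ may be arbitrary. A \emph{presentation} is a position of $\beta$ together with finitely many cups and caps, at disjoint heights, that contain the ends and all critical points of $\beta$. Any Morse position gives a presentation.

From now on, levels lie in the gaps between consecutive boxes. A gap, or a level in it, is \emph{thick} if it has a cup just below and a cap just above. It is \emph{thin} if it has a cap just below and a cup just above. The \emph{complexity} of a presentation is the list of the numbers $j$ of its thick gaps, in non-increasing order. We compare lists lexicographically. A presentation of least complexity is \emph{minimal}.

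A \emph{reducing disk} for a level $S$ is a properly embedded disk $D$ in $X^-$ or $X^+$ with the following properties. It misses $U$ and meets $B$ at most once. Its boundary bounds a disk $D'\subset S$ that contains $|D\cap B|$ punctures and at least one vertex. A cup just below $S$ gives a lower reducing disk, and a cap just above gives an upper one.

Let $D$ be a lower reducing disk. The ball $Z$ bounded by $D\cup D'$ meets $B$ in at most one arc, which is unknotted in $Z$. So an isotopy supported near $Z$ carries $Z$ to a short cylinder just below $D'$, and moves no other part of $\beta$. We make this cylinder a new cup, and discard any old boxes that no longer meet $\beta$. We call this \emph{shrinking} $D$. Upper reducing disks are shrunk to caps in the same way.

\begin{lem}\label{shrink}
Shrinking does not increase complexity. In a minimal presentation, a level with a cap just below it has no lower reducing disk, and a level with a cup just above it has no upper reducing disk.
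\end{lem}

\nibf{Proof.} Shrink a lower reducing disk for $S$. No old level gains points of $\beta$. Every new thick gap contains an old one, except possibly the gap containing $S$. If $S$ had a cup just below it, then $S$ is thick afterwards only if it was thick before. So in this case complexity does not increase.

Suppose that $S$ had a cap just below it, and let $S_0$ be the nearest thick level below $S$. Only caps lie between them. So $j(S)<j(S_0)$, and the strands through $D'$ run down to $S_0$. These strands lie in $Z$, and shrinking removes them from $S_0$. The entry $j(S_0)$ is thus replaced by at most two smaller entries, and complexity drops. The upper case is symmetric. \hfill$\Box$

\smallskip

Call a circle in $S\setminus G$ \emph{trivial} if it bounds a disk in $S\setminus G$. A \emph{shortcut} is a disk in $X^\pm$, missing $B$ and the interior of $U$, whose boundary is either a nontrivial circle in $S$ or the union of a corner and an arc in $S$. This circle or arc is its \emph{trace}. Every shortcut gives a reducing disk on the same side, in one of four ways.

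\begin{enumerate}
\item[(i)] If the trace is a circle with no punctures on one side, the shortcut is itself a reducing disk.
\item[(ii)] If the corner is not on an end arc, take the frontier of a regular neighbourhood of the shortcut and the adjacent arc of $\beta$.
\item[(iii)] If the corner is on an end arc, the trace is a loop bounding a petal. The frontier of a regular neighbourhood of the shortcut and the adjacent arc of $\beta$ then consists of two once-punctured disks. One is a reducing disk, with $D'$ a neighbourhood of the petal and its base vertex. The other, $D_0$, has its boundary just inside the petal. It is a reducing disk if the petal contains another vertex.
\item[(iv)] If the trace is a circle with two punctures on each side, we call the shortcut \emph{meridional}. Choose a side containing a vertex, and band the shortcut to a small disk around one of the punctures on that side.
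\end{enumerate}
These are all the cases, since a circle surrounding one puncture cannot bound a disk missing $B$.

\begin{lem}\label{thick}
Let $S$ be a thick level of a minimal presentation, with $j\ge2$.
\begin{enumerate}
\item[(a)] There are no lower and upper reducing disks with disjoint boundaries.
\item[(b)] The trace of a shortcut meets the boundary of every reducing disk on the other side.
\item[(c)] There are no lower and upper shortcuts whose traces are disjoint away from the vertices.
\end{enumerate}
\end{lem}

\nibf{Proof.} (a) Let $D$ and $D_1$ be such disks, with $D$ lower. Shrink both. The disks $D'$ and $D_1'$ are disjoint or nested. If they are disjoint, slide the new cap below the new cup. If $D_1'\subset D'$, enclose both new boxes in one box over $D'$. This box is a cup: otherwise it would contain all of $\beta$, and $K'$ would lie in a ball. The case $D'\subset D_1'$ is symmetric. In each case the entry $j(S)$ is replaced by smaller entries, contrary to minimality.

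(b) In cases (i)--(iii), the boundary of the associated reducing disk lies close to the trace and its vertices, so (a) applies. In case (iv), suppose that the trace misses the boundary of a reducing disk $D_1$ on the other side. Use the side of the trace that contains $D_1'$, and choose the puncture and the band outside $D_1'$. Again (a) applies.

(c) The shortcuts cannot both be meridional, since $\mu^+\ne\pm\mu^-$. So if the traces share no vertex, (b) applies. Suppose they share a vertex. Then both shortcuts have corners, and since $j\ge2$, at most one is on an end arc.

If neither is on an end arc, shrinking produces an adjacent minimum and maximum of $\beta$ whose traces meet in one point. They cancel, and $j(S)$ drops by two.

Otherwise, say the lower shortcut is on $c_1$, and the upper trace joins $w_1$ to $w_2$. If this trace lies inside the petal, the two reducing disks can be chosen with nested boundaries, contrary to (a). If it lies outside, and the petal contains another vertex, then $D_0$ contradicts (a). In the remaining case, shrink both reducing disks. The two new boxes lie over disks whose union is a once-punctured disk containing only the vertices $w_1$ and $w_2$. One box over this union is a cap, with the single strand $w_2$. So $j(S)$ drops by one, contrary to minimality. \hfill$\Box$

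\subsection{Thick and thin levels can be made clean}

Fix a minimal presentation. A trivial circle of $Q\cap S$ bounds a disk in $Q$. So an innermost one on $S$ can be removed by an isotopy of $Q$, which only deletes curves of intersection with levels. We call this \emph{removing trivial circles}.

Suppose that some curve of $Q\cap S$ is inessential in $Q$ and is not a trivial circle. Choose one that is innermost in $Q$ among such curves. The disk it cuts off from $Q$ meets $S$ otherwise only in trivial circles, and surgery along these turns it into a shortcut. We call the position of $Q$ \emph{low} or \emph{high} according to the side of this shortcut. A priori it may be both. If it is neither, removing trivial circles makes $Q$ clean at $S$.

By Lemma~\ref{shrink}, a thin level has no reducing disks, and hence no shortcuts. Choose one level in each thin gap, and make $Q$ clean at all of them. All later isotopies will be supported away from these levels. Note that a disk in $Q$ with at most one corner, cut off by a curve on another level, is disjoint from them.

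\begin{lem}\label{types}
\textup{(a)} $Q$ can be made clean at any thick level with $j\ge2$.

\textup{(b)} In a thin gap with $j\ge2$, all levels at which $Q$ is clean have the same type.
\end{lem}

\nibf{Proof.} (a) Let $D$ and $D_1$ be the reducing disks given by the cup just below $S$ and the cap just above. Sliding $Q$ radially off a slightly enlarged copy of $D$ gives a position that misses $D$. By Lemma~\ref{thick}(b), this position is not high. Likewise there is a position that misses $D_1$, and it is not low.

Join these two positions by a generic isotopy. By Lemma~\ref{thick}(c), no position is both low and high. A centre tangency creates or deletes a trivial circle, and has no effect on being low or high. The curves just before and just after a saddle tangency can be made disjoint away from the vertices. So, again by Lemma~\ref{thick}(c), a saddle cannot lead directly between a low and a high position. Hence some position is neither low nor high.

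(b) Move the level through the gap, with $Q$ in general position. Every inessential curve that appears is a trivial circle. So each transverse position becomes clean when trivial circles are removed, and has a type. A saddle alters at most two of the other curves, and so at most four cycles. By Proposition~\ref{clean} there are at least $m+1\ge7$ cycles. One of them survives, and the type does not change. \hfill$\Box$

\subsection{Lower cycles persist upwards}

\begin{prop}\label{up}
Let $S$ be a thick level of a minimal presentation, with $j\ge2$, at which $Q$ is clean of lower type. Then there is a thin level above $S$, and the next one has $j\ge2$ and is of lower type. The same holds with up and down exchanged.
\end{prop}

\nibf{Proof.} Let $S^+$ be the next chosen thin level above $S$, if there is one. We modify the presentation, the level $S$ and the surface $Q$, always below $S^+$, while maintaining these conditions:
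\begin{enumerate}
\item[(1)] the presentation is minimal, and all boxes above $S$ and below $S^+$ are caps;
\item[(2)] $Q\cap S$ has no trivial circles, and no lower piece is a shortcut;
\item[(3)] $j\ge2$, and there are at least $m$ clusters on an end arc $c_1\subset V^-$.
\end{enumerate}
They hold at the start by Proposition~\ref{clean}.

\smallskip
\nibf{Pushing.} Let $D$ be an upper reducing disk that lies below $S^+$ and misses the clusters and the arc of $\beta$ from $w_1$ to $w_2$. Suppose also that $\partial D$ misses the loops of the cycles. These loops surround at least two punctures, so $w_1\notin D'$. Hence the ball cut off by $D$ misses the clusters and that arc.

Shrink $D$, move $S$ above the new cap, and remove trivial circles. The clusters survive, and so do $w_1$ and $w_2$. By Lemma~\ref{shrink}, the presentation is still minimal, and the new level has no lower reducing disk, hence no lower shortcut. So (1)--(3) hold, and $j$ has decreased. We call this \emph{pushing across} $D$.

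\smallskip
\nibf{Case 1: some upper piece is a shortcut.} By Proposition~\ref{kink} and (3), it is not a monogon on $c_0$ or $c_2$.

It is also not meridional. If it were, take a cycle of order $n$ and two of its edges with different values of $\psi$. They form an essential curve disjoint from a meridian of $V^+$, so this curve is $\pm\mu^+$. Lemma~\ref{cycle}(a) then gives $p\le2(n-1)$. So every cycle would use more than half of the $p$ corners on $c_1$, contrary to (3).

The shortcut is therefore of type (i), (ii) or (iii). It is disjoint from $S^+$, so its reducing disk lies below $S^+$. In type (i), push the disk off $Q$. In types (ii) and (iii), the disk meets $Q$ only near corners on the arcs of $K'$ lying over the shortcut's arc of $\beta$. The clusters have no such corners. In all three cases we can push across the disk.

\smallskip
\nibf{Case 2: no upper piece is a shortcut.} By (2), $Q$ is clean at $S$. By Proposition~\ref{clean} there are in fact at least $m+1$ clusters on $c_1$. If the next box above $S$ is not a cap, or there is no such box, we stop. Otherwise let $D$ be the upper reducing disk given by that cap.

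A circle of $Q\cap D$ lifts to a closed curve in $F$, so it does not surround a puncture of $D$. It bounds a disk in $Q$, which misses $S$ and $S^+$ because $Q$ is clean at both. So we can remove all such circles by an isotopy that misses these levels. If $Q\cap D$ is now empty, push across $D$.

If not, take an outermost arc of $Q\cap D$ that cuts off an unpunctured subdisk, and isotope $Q$ across that subdisk. This transfers a band from one upper piece to the lower side. Only that piece and its lower neighbours change. A cluster contains all neighbours of its cycles, so at most one cluster is affected, and (3) holds.

Every new lower piece contains an old one, and so contains an arc or circle that is essential in $Q$. Therefore every inessential curve of the new position bounds an upper piece. After removing trivial circles, (2) holds. The number $|Q\cap\partial D|$ has decreased. We return to Case 1, or to Case 2 with the same disk $D$.

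\smallskip

Each step decreases $j$, or keeps $j$ and decreases $|Q\cap\partial D|$. So the process stops. At that point $Q$ is clean at $S$, of lower type, and $j\ge2$. Since $\beta$ meets $S$, there is a box above $S$, and it must be a cup. Thus $S^+$ exists and lies in the same thin gap as $S$. By Lemma~\ref{types}(b), $S^+$ is of lower type. Nothing near $S^+$ has been moved, so this was true in the original presentation. \hfill$\Box$

\begin{thm}\label{onebridge}
The dual knot $K'$ is one-bridge.
\end{thm}

\nibf{Proof.} Take a minimal presentation, and suppose first that every thick gap has $j\ge2$. By Lemma~\ref{types}(a), make $Q$ clean at one level in each thick gap. By Proposition~\ref{up}, the lowest of these levels is not of upper type, and the highest is not of lower type. So some thick level of lower type is followed by one of upper type. By Proposition~\ref{up} again, the thin level between them has both types. This contradicts Proposition~\ref{clean}.

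Hence some thick level has $j=1$. Its two reducing disks cut off balls containing the two halves of $\beta$. Lifting, we see that each of the two arcs $K'\cap V^\pm$ lies in a ball that meets $T$ in a disk. The boundary of such a ball meets $K'$ twice, and so gives an incompressible annulus in $M$. Since $M$ is hyperbolic, the annulus is boundary parallel. If it were parallel away from the ball, the complement of the ball in $Y$ would also be a ball, and $Y$ would be $S^3$. So each arc is unknotted in its ball, and therefore in $V^\pm$. \hfill$\Box$

\section{Solutions}

\nibf{Proof of Theorem~\ref{berge}.} After taking a mirror image we may assume that the slope $p$ is positive. By (F2) we may assume that $K$ is hyperbolic. If $m\le5$, then $K'$ is one-bridge by Lemma~\ref{arith} and (F3). If $m\ge6$, it is one-bridge by Theorem~\ref{onebridge}. Now apply (F1). \hfill$\Box$

\smallskip

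\nibf{Proof of Theorem~\ref{tangles}.} Since $P$ is rational and $N(O+P)$ is the unknot, $\wt O$ is the exterior of a knot $K\subset S^3$. The covering involution extends to a strong inversion of $K$, with $O$ as the quotient of the exterior. The tangle $R$ determines a nontrivial surgery on $K$ that yields the double branch cover of $b(p,q)$.

If $K$ is trivial, then $O$ is rational, and we are in Class 1. Suppose that $K$ is nontrivial. Then the surgery yields neither $S^3$~\cite{GL} nor $S^1\times S^2$~\cite{Gab}. If $K$ is a torus knot, then $O$ is a generalized Montesinos tangle by Ernst~\cite{Ern} (see also~\cite[Section 4]{BV}), and we are in Class 2. Otherwise the surgery is integral by (F2), so $P$ and $R$ have distance one. Theorem~\ref{berge} places the solution in Class 3.

Conversely, a Berge knot has tunnel number one, and so is strongly invertible. The quotient of its exterior is a tangle $O$. The meridian and a lens space slope give rational tangles $P$ and $R$. Here $N(O+P)$ is the unknot, and $N(O+R)$ is a four-plat by~\cite{HR}. \hfill$\Box$

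\smallskip

The prime tangle found in~\cite{BV} for the product $b(5,1)$ lies in Class 2; it comes from the trefoil. The $(-2,3,7)$ pretzel knot gives solutions in Class 3, with products $b(18,5)$ and $b(19,7)$ up to mirror image.

\smallskip

\nibf{Proof of Corollary~\ref{asym}.} By (F2), a counterexample $K$ is hyperbolic. An isometry of its complement extends to a finite order symmetry of $(S^3,K)$. An orientation-reversing symmetry would give lens space surgeries at both $p$ and $-p$, contrary to~\cite{CGLS}. Wang and Zhou~\cite{WZ} proved that a non-torus knot with a nontrivial cyclic surgery has no symmetry other than a strong inversion. Theorem~\ref{berge} excludes strong inversions. \hfill$\Box$

\section{Conclusion}

When a protein turns an unknot into a four-plat by exchanging two rational tangles, the outside tangle is rational or comes from a Berge knot. No bound on the crossing number of the product is needed, and no hypothesis on the shape of the DNA. For a given product, the knots that occur can be read off from Berge's list, as tabulated in~\cite{Gr13}.

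\subsection{Future Directions}

The symmetry was used to keep cycles on the end arcs, to exclude cycles on both sides of a level, and to show that the classes of wings cannot cancel. Without it, Lemma~\ref{cycle} and the count~\eqref{count} still hold.

\smallskip
\nibf{Question 1:} \emph{Is every knot with a lens space surgery invertible?}
\smallskip

By Corollary~\ref{asym}, and since Berge knots are invertible, this is now equivalent to the Berge conjecture.

Our argument also needs $p-2g$ to be large. Some such condition is necessary: Baker~\cite{Bak20} found bands from the $(-2,3,5)$ pretzel knot to four-plats that lift to knots of tunnel number two. The most natural remaining substrate is the two-component unlink, studied by Baker, Buck and Lecuona~\cite{BBL}. There the analogue of the count~\eqref{count} gives only two clusters.

\smallskip
\nibf{Question 2:} \emph{Does every band from the unlink to a four-plat lift to a doubly primitive knot in $S^1\times S^2$?}
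\smallskip

Finally, many experiments begin with a knotted or linked substrate.

\smallskip
\nibf{Question 3:} \emph{Which outside tangles solve the equations when substrate and product are both four-plats, and $P$ and $R$ have distance one?}

\end{document}
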